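\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Bending laminations of anti-de Sitter convex hulls and quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be any achronal meridian in $\partial AdS^3$ which is not contained in a plane. The two bending laminations of its convex hull assemble into a simply connected Riemann surface with a holomorphic quadratic differential. We prove that every non-zero holomorphic quadratic differential on the disk or on the plane comes from exactly one meridian, up to isometry. It follows that bending gives a bijection between non-Fuchsian maximal globally hyperbolic $AdS$ $3$-spacetimes with a complete Cauchy surface and Riemann surfaces with a non-zero holomorphic quadratic differential. This extends Mess's bending conjecture, both existence and uniqueness, from closed surfaces to all surfaces, with no boundedness or integrability hypothesis. Uniqueness follows from a monotonicity property of earthquakes.
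\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Meridians in $\partial AdS^3$}

Write $\RP^1=\R/\pi\mathbb Z$. Let $G$ be the universal cover of $\mathrm{PSL}_2(\R)$, seen as a group of increasing diffeomorphisms of $\R$ commuting with $a\mapsto a+\pi$. The space $AdS^3=\mathrm{PSL}_2(\R)$ has boundary $\RP^1\times\RP^1$. Isometries are always assumed to preserve orientation and time orientation, so they lift to the action of $G\times G$ on $\R^2$.

\begin{defi}
A \emph{meridian} is a continuous curve $\Lambda\subset\R^2$, invariant under translation by $(\pi,\pi)$, along which the abscissa $a$ and the ordinate $b$ are non-decreasing. Modulo $(\pi,\pi)$ it is an oriented circle. It is \emph{planar} if it is the graph of an element of $G$ or a staircase with steps of length $\pi$.
\end{defi}

These are the achronal meridians of $\partial AdS^3$, and the planar ones bound space-like or light-like planes. The graph of any orientation-preserving circle homeomorphism is a meridian. A meridian may also contain horizontal or vertical segments, which are light-like. From now on $\Lambda$ is a non-planar meridian.

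\subsection{The bending surface}

The boundary of a space-like plane is the graph of some $g\in G$. Call $A(g)=\{(a,b)\in\Lambda: g(a)=b\}$ its \emph{contact set}. Let $\Sigma_+$ (resp.\ $\Sigma_-$) be the set of $g\in G$ whose graph lies weakly above (resp.\ below) $\Lambda$ and touches it in at least two points per period. These are the space-like support planes of the two sides of the convex hull of $\Lambda$. They are the trees dual to the two bending laminations, the bending measure being the $AdS$ length in $\Sigma_\pm$. They are also the initial and final singularities of the domain of dependence of $\Lambda$, see \cite{mess,BB}.

Mess \cite{mess} asked whether the two bending laminations can be prescribed, uniquely, when $\Lambda$ is invariant under a closed surface group. In general, a pair of laminations drawn on a given circle can fill and still not be realizable \cite[Section 6.2]{MS}. We therefore forget the circle, and record only how the two laminations cross. Two disjoint subsets of a circle are \emph{linked} if there are four cyclically ordered points lying alternately in one and in the other.

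\begin{defi}
The \emph{bending surface} of $\Lambda$ is
\[X_\Lambda=\{(g,h)\in\Sigma_+\times\Sigma_-~:~A(g)\text{ and }A(h)\text{ are disjoint and linked}\}.\]
\end{defi}

By a \emph{flat surface} we mean a connected Riemann surface with a non-zero holomorphic quadratic differential $q$. Away from the zeros, $q=(dx+i\,dy)^2$ in \emph{natural coordinates}. The metric $|q|$ need not be complete or have finite area.

\begin{introthm}\label{tm:main}
\begin{enumerate}
\item For every non-planar meridian $\Lambda$, the space $X_\Lambda$ is a simply connected flat surface. Its natural coordinates $x$ and $y$ are arclength in $\Sigma_+$ and in $\Sigma_-$.
\item Every isomorphism of flat surfaces $X_\Lambda\to X_{\Lambda'}$ is induced by a unique isometry of $AdS^3$ sending $\Lambda$ to $\Lambda'$.
\item Every simply connected flat surface is isomorphic to some $X_\Lambda$.
\end{enumerate}
\end{introthm}

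\subsection{Globally hyperbolic spacetimes}

We consider oriented and time-oriented maximal globally hyperbolic $AdS$ $3$-spacetimes with a complete Cauchy surface. They are quotients of domains of dependence of meridians \cite{barbot,BB}. Such a spacetime is \emph{Fuchsian} if the meridian bounds a space-like plane.

\begin{introthm}\label{tm:spacetimes}
The bending surface induces a bijection between the non-Fuchsian spacetimes of this class, up to isometry, and flat surfaces, up to isomorphism. The flat surface is homeomorphic to the Cauchy surfaces of the spacetime.
\end{introthm}

The topology is arbitrary, and so is the behavior of $q$ at the ends. For instance $q$ may have poles of any order, or essential singularities, at punctures.

\subsection{Fixed points of compositions of earthquakes}

A \emph{parameterized acausal meridian} is a map $u:\RP^1\to\partial AdS^3$ whose two components are orientation-preserving homeomorphisms.

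\begin{introthm}\label{tm:laminations}
Let $\lambda_+,\lambda_-$ be non-zero measured laminations on $\mathbb H^2$. Up to isometry, at most one parameterized acausal meridian $u$ has bending laminations $u_*\lambda_+$ and $u_*\lambda_-$. In particular, the composition of the left earthquakes along two non-zero bounded measured laminations has at most one fixed point in the universal Teichm\"uller space.
\end{introthm}

This answers the uniqueness question of Merlin and Schlenker \cite{MS}, who proved existence for bounded laminations that strongly fill.

\subsection{Related results}

\subsubsection*{Closed surfaces}
Filling pairs of laminations on a closed surface correspond to quadratic differentials \cite{GM}. So for closed surfaces of genus at least $2$, Theorem \ref{tm:spacetimes} is Mess's bending conjecture. In that case existence is due to Bonsante and Schlenker \cite{BS}. Uniqueness was recently proved by Prosanov, Schlenker and Smith \cite{PSS}, through the infinitesimal rigidity of smooth convex domains. We use the existence theorem of \cite{BS}, but not \cite{PSS}. The hyperbolic counterparts are \cite{BO,DS}.

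\subsubsection*{Non-compact situations}
Besides \cite{MS}, the bending problem was solved for ideal polyhedra in \cite{DMS}. Benedetti and Bonsante \cite{BB} classify the spacetimes of Theorem \ref{tm:spacetimes} by the induced metric and the bending of \emph{one} side of the convex core. Parameterizations by maximal surfaces, as in \cite{KS,tamburelli}, involve a different quadratic differential.

\subsubsection*{Pairs of laminations}
The surface $X_\Lambda$ is a version of Guirardel's core \cite{guirardel}. Sagman and \v Sari\'c \cite{SS} build a flat surface from a filling pair of laminations of finite Dirichlet integral, on a surface of any type.

\subsubsection*{Methods}
Support maps come from Thurston's proof of the earthquake theorem \cite{thurston}. The key to uniqueness, Lemma \ref{lm:mono}, is in the spirit of Kerckhoff's monotonicity of angles along earthquakes \cite{kerckhoff}. Putting two solutions in a forbidden relative position by a M\"obius map is a familiar device, see \cite{HS}. The existence proof is modeled on Carath\'eodory's kernel theorem.

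\subsection{Examples and limitations}

Section \ref{sc:examples} gives explicit examples. Theorem \ref{tm:main} shows that $q$ determines whether $\Lambda$ contains light-like segments, but we do not give an explicit criterion for this.

\section{Background material}

\subsection{The matrix model}\label{ssc:model}

We give $2\times2$ matrices the quadratic form $\langle Y,Y\rangle=-\det Y$. Let $\vec a=(\cos a,\sin a)$. Each $g\in G$ has a matrix in $\mathrm{SL}_2(\R)$, still denoted $g$, such that $g\vec a$ has argument $g(a)$. For $\xi=(a,b)$ set
\[L_\xi(Y)=\det(\vec b,Y\vec a),\qquad\text{so that}\qquad L_\xi(g)=|g\vec a|\,\sin(g(a)-b).\]
A meridian is non-planar exactly when the linear forms $L_\xi$ of its points span the dual of the space of matrices. If $\det Y<0$, the argument of $Y\vec a$ decreases with $a$, and hence
\begin{equation}\label{eq:two}
\xi\mapsto L_\xi(Y)\text{ has exactly two zeros on any meridian, and changes sign at both.}
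\end{equation}

The boundary point $\zeta=(a_0,b_0)$ is represented by the rank one matrix $\hat\zeta$ with $L_{(a,b)}(\hat\zeta)=\sin(a-a_0)\sin(b-b_0)$. The domain of dependence of $\Lambda$ is
\[\Omega(\Lambda)=\{m\in \mathrm{SL}_2(\R): L_\xi(m)>0\text{ for all }\xi\in\Lambda\}.\]
Let $\pr:\mathrm{SL}_2(\R)\to\R^2$ send a matrix to its traceless symmetric part. This map is proper, and two points in the same fiber satisfy $\langle m,m'\rangle\geq-1$. We use two standard facts, see \cite[Section 4]{BSe}.
\begin{itemize}
\item[(F1)] If $L_\xi(\hat\zeta)\geq0$ for all $\xi\in\Lambda$, then $\hat\zeta$ represents a point of $\Lambda$.
\item[(F2)] Suppose that $\pr$ maps $S\subset\Omega(\Lambda)$ homeomorphically onto $\R^2$, and that $\langle m,m'\rangle<-1$ for distinct $m,m'\in S$. Then $S$ is a Cauchy surface of $\Omega(\Lambda)$ and $S\cup\Lambda$ is a closed disk.
\end{itemize}

The \emph{mirror symmetry} $(a,b)\mapsto(-a,-b)$ exchanges $\Sigma_+$ and $\Sigma_-$ and reverses the orientation of meridians. We mostly state results for $\Sigma_+$, and use their mirror images freely.

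\subsection{Support maps}\label{ssc:support}

For an interval $I=[v,u]$ of length in $(0,\pi)$, let $E_I$ be the matrix with $E_I\vec v=\vec v$ and $E_I\vec u=-\vec u$. The translation $\exp(wE_I)\in G$, for $w>0$, moves the interior of $I$ backward, towards $v$, where its derivative is $e^{-2w}$.

An \emph{upper contact point} is a point where $\Lambda$ is touched from above by the graph of some $g\in G$. For such a $g$ we have $0\leq g(a)-b<\pi$ on $\Lambda$, so $L_\xi(g)\geq0$ with equality exactly on $A(g)$. An upper contact point on a horizontal segment of $\Lambda$ must be its left end, and on a vertical segment it must be its top. A \emph{lower} contact point must be the right end or the bottom.

Let $g\neq g'$ be in $\Sigma_+$. We cannot have $g\leq g'$, since the two graphs would be tangent at two points of $A(g')$. The same holds with $g$ and $g'$ exchanged. Hence $g^{-1}g'=\exp(wE_N)$ with $w>0$ and $N=\{g'\leq g\}$. The interval $N$ contains the abscissae of $A(g')$, and its interior contains no abscissa of $A(g)$. So the points of $\Lambda$ over the interior of $N$ lie in a single \emph{gap}, that is, component of $\Lambda\setminus A(g)$, and the closure of this gap contains $A(g')$. We say that $g'$ lies \emph{beyond} this gap.

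\subsection{Nested translations}

\begin{lemma}\label{lm:nested}
In an affine coordinate, let $I_j=[v_j,u_j]$ be intervals with $I_1\supset\dots\supset I_N$ and $|I_1|\leq D$. Let $T_j=\exp(w_jE_{I_j})$ with $w_j>0$, let $\Phi=T_1\circ\dots\circ T_N$, and let $W_j=w_1+\dots+w_j$. For $x\in I_N$,
\[\Phi'(x)\leq\frac{D^2e^{-2W_N}}{(u_N-x)^2},\qquad 0\leq\frac{\partial\Phi(x)}{\partial v_j}\leq\frac{D^2\,(e^{-2W_{j-1}}-e^{-2W_j})}{(u_j-v_j)^2}.\]
\end{lemma}

\begin{proof}
In the coordinate $1/(u_j-x)$, the map $T_j$ is a homothety of ratio $e^{-2w_j}$. Therefore
\begin{equation}\label{eq:T}
T_j'(x)=e^{-2w_j}\frac{(u_j-T_jx)^2}{(u_j-x)^2},\qquad \frac{\partial T_j(x)}{\partial v_j}=(1-e^{-2w_j})\frac{(u_j-T_jx)^2}{(u_j-v_j)^2}.
\end{equation}
Apply the chain rule. Since $u_j\leq u_{j-1}$, the numerator coming from $T_j$ is at most the denominator coming from $T_{j-1}$.
\end{proof}

The first bound passes to the limit for solutions of $\Phi^{-1}\dot\Phi=E_{I(t)}$ with nested intervals $I(t)$.

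\subsection{Leaves of flat surfaces}

In a simply connected flat surface, a vertical or horizontal leaf which avoids the zeros is a properly embedded line, and a vertical and a horizontal leaf meet at most once. This follows from the uniqueness of geodesic arcs \cite[\S14]{strebel}. The ends of all these leaves are therefore cyclically ordered. The words \emph{almost every} and \emph{negligible}, for leaves and their ends, refer to the transverse measures $|dx|$ and $|dy|$.

\section{The bending surface}\label{sc:surface}

In this section we prove part (1) of Theorem \ref{tm:main}, and explain how $X_\Lambda$ is attached to $\Lambda$.

\subsection{Local structure}

\begin{lemma}\label{lm:arc}
Let $g\in\Sigma_+$, let $J,J'$ be distinct gaps of $A(g)$, and let $\alpha,\alpha'$ be interior points of $a(J),a(J')$. Consider the elements of $\Sigma_+$ near $g$ with contact points over both components of $\RP^1\setminus\{\alpha,\alpha'\}$.
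\begin{enumerate}
\item They form a bi-Lipschitz arc $(g_t)$ through $g_0=g$, which lies beyond $J$ for $t>0$ and beyond $J'$ for $t<0$.
\item For almost every $t$, the set $A(g_t)$ has two points, and $g_t^{-1}\dot g_t$ is a positive multiple of $E_I$, where $I\ni\alpha$ is bounded by their abscissae.
\item If $\Lambda_k\to\Lambda$, the corresponding arcs for $\Lambda_k$ exist in a fixed neighborhood of $g$. They converge uniformly, together with their arclength functions.
\end{enumerate}
\end{lemma}

\begin{proof}
Take affine coordinates $x,y$ on the two factors in which $\alpha=\infty$, $\alpha'=0$ and $g(x)=x$. The elements of $G$ near $g$ are $x\mapsto p_t(\lambda x+\kappa)$, where $p_t(y)=y/(1+ty)$ and $(t,\lambda,\kappa)$ is near $(0,1,0)$. Fix a small compact neighborhood $V$ of $A(g)$ avoiding $x=0$. Outside $V$, these elements lie strictly above $\Lambda$. So the condition is that the line $y=\lambda x+\kappa$ lies above the compact set
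\[\{(x,p_t^{-1}y):(x,y)\in\Lambda\cap V\}\]
and touches it on both sides of $x=0$. There is exactly one such line, the upper support line of the convex hull of this set over $x=0$. It depends continuously on $t$ and on $\Lambda$. This defines $g_t$.

For $t<t'$, the interval $N=\{g_{t'}\leq g_t\}$ has $\alpha$ in its interior. Both $N$ and the closure of its complement contain contact abscissae on either side of $\{\alpha,\alpha'\}$. So $\alpha'\notin N$, and the endpoints of $N$ stay in two fixed compact intervals, one on either side. Hence $g_t^{-1}g_{t'}=\exp(wE_N)$ with $E_N$ bounded and $w$ comparable to $t'-t$. This gives (1), and shows that $\det\dot g_t<0$ wherever $\dot g_t$ exists.

At such a $t$ and for $\xi\in A(g_t)$, the function $t'\mapsto L_\xi(g_{t'})$ has a minimum, so $L_\xi(\dot g_t)=0$. Now (2) follows from \eqref{eq:two}. The velocity $\dot g_t$ is determined by $g_t$ and its two contact points, since $g_t(\alpha)=1/t$. So in (3) the velocities converge boundedly almost everywhere, and the arclengths converge.
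\end{proof}

\begin{prop}\label{pr:local}
Each point of $X_\Lambda$ has a neighborhood made of $2n\geq4$ Euclidean squares glued cyclically around a corner. In each square, $g$ depends only on one coordinate $x$ and $h$ only on the other coordinate $y$, both with unit speed.
\end{prop}

\begin{proof}
Let $(g,h)\in X_\Lambda$. The contact sets are disjoint and compact. So we can cut $\Lambda$, at points outside them, into arcs $I_1,\dots,I_{2n}$ such that $A(g)$ meets exactly the odd arcs and $A(h)$ exactly the even ones. Linking means that $n\geq2$.

If $(g',h')\in X_\Lambda$ is close to $(g,h)$, then $A(g')$ is close to a subset of $A(g)$ and meets at least two odd arcs. So either $g'=g$, or $g'$ lies beyond the gap containing some even arc $I_i$ and touches $\Lambda$ near both ends of this gap. By Lemma \ref{lm:arc}, these $g'$ form an arc issuing from $g$, which we call the $i$-th leg. Its elements touch $I_{i-1}$ and $I_{i+1}$ only. For odd $i$ there is likewise an $i$-th leg issuing from $h$.

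An element of the $i$-th leg and an element of the $j$-th leg, with $i$ even and $j$ odd, have linked contact sets exactly when $j=i\pm1$ modulo $2n$. The squares are the products of consecutive legs, parameterized by arclength.
\end{proof}

The changes of coordinates have the form $(x,y)\mapsto(\pm x+c,\pm y+c')$, and the cone angles are $n\pi$. So $X_\Lambda$ will be a flat surface once we know that it is connected and oriented.

\subsection{The bending surface as a Cauchy surface}

Let $(g,h)\in X_\Lambda$ and $R=h^{-1}g$. Since the contact sets are disjoint, $R(a)>a$ for all $a$. Let $a_1\leq a_2\leq a_3\leq a_4\leq a_1+\pi$ be the abscissae of alternating contact points, the first in $A(g)$. Monotonicity of $\Lambda$ gives
\begin{equation}\label{eq:R}
R(a_1)\leq a_2\leq a_3,\qquad R(a_3)\leq a_4\leq a_1+\pi.
\end{equation}
So $R$ has translation number $\theta\in(0,\pi/2]$, and is conjugate to $a\mapsto a+\theta$. Since $\det(g-h)=2-2\cos\theta$, we can define
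\[m(g,h)=\frac{g-h}{2\sin(\theta/2)}\in\Omega(\Lambda).\]

\begin{lemma}\label{lm:compact}
Let $\Lambda_k\to\Lambda$ and $z_k\in X_{\Lambda_k}$. If $m(z_k)$ is bounded, a subsequence of $(z_k)$ converges to a point of $X_\Lambda$.
\end{lemma}

\begin{proof}
Write $z_k=(g_k,h_k)$. For $\xi\in\Lambda_k$, the numbers $L_\xi(g_k)$ and $-L_\xi(h_k)$ are non-negative and their sum is bounded. As $\Lambda$ is non-planar, $g_k$ and $h_k$ are bounded. Take limits $g$ and $h$. Their matrices differ, again because $\Lambda$ is non-planar. So $g-h$ is a non-zero multiple of a limit of $m(z_k)$, and is invertible. Hence $g>h$ everywhere and the contact sets are disjoint. Limits of alternating contact points show that they are linked.
\end{proof}

\begin{lemma}\label{lm:acausal}
For distinct $z_1,z_2\in X_\Lambda$ we have $\langle m(z_1),m(z_2)\rangle<-1$.
\end{lemma}

\begin{proof}
Write $z_i=(g_i,h_i)$, $P=g_1-g_2$ and $Q=h_2-h_1$. It suffices to prove that $\det(P+Q)<0$. Indeed the vectors $Y_i=g_i-h_i$ then satisfy $-2\langle Y_1,Y_2\rangle>\det Y_1+\det Y_2$. By Section \ref{ssc:support}, each of $P,Q$ vanishes or has negative determinant. So we may assume that neither vanishes. We show that $P\vec a$ and $Q\vec a$ never point in opposite directions. Then $P+tQ$ is invertible for all $t\geq0$, which gives the result.

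The graphs of $g_1$ and $g_2$ cross at points $\eta_i=(\alpha_i,\beta_i)$ with $\eta_1<\eta_2<\eta_3=\eta_1+(\pi,\pi)$, in the product order on $\R^2$. We number them so that $g_1\leq g_2$ on $[\alpha_1,\alpha_2]$. Then $A(g_i)$ has a lift between $\eta_i$ and $\eta_{i+1}$. Let $K_i$ be the smallest arc of $\Lambda$ containing this lift. Define $\eta_i'$ and $K_i'$ similarly from $h_1,h_2$, with $h_2\leq h_1$ on $[\alpha_1',\alpha_2']$.

By linking, we can choose the lifts so that the interiors of $K_1$ and $K_1'$ share a point $\xi_1$. The interiors of $K_2$ and $K_2'$ share a point modulo $(\pi,\pi)$. Its lift between $\xi_1$ and $\xi_1+(\pi,\pi)$ lies in $K_2\cap K_2'$. Therefore
\begin{equation}\label{eq:eta}
\eta_i'\leq\eta_{i+1}\quad\text{and}\quad\eta_i\leq\eta'_{i+1}\qquad(i=1,2).
\end{equation}

Let $\rho[v,u](a)$ be the argument of $E_{[v,u]}\vec a$, equal to $v$ at $a=v$. This is a lifted reflection. It is decreasing in $a$, and $\rho[u,v+\pi]=\rho[v,u]+\pi$. It is non-decreasing in each of $v$ and $u$, as one sees by sending the other to infinity.

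Let $\bar g$ be the midpoint of the geodesic segment from $g_1$ to $g_2$, and define $\bar h$ similarly. Each of them lies strictly between the two maps defining it wherever these differ, so $\bar g>\bar h$. The matrices $P$ and $Q$ are positive multiples of $\bar gE_{[\alpha_1,\alpha_2]}$ and $\bar hE_{[\alpha_1',\alpha_2']}$. So $P\vec a$ and $Q\vec a$ have arguments
\[c_P=\bar g\circ\rho[\alpha_1,\alpha_2]=\rho[\beta_1,\beta_2]\circ\bar g,\qquad c_Q=\bar h\circ\rho[\alpha'_1,\alpha'_2]=\rho[\beta'_1,\beta'_2]\circ\bar h.\]
By \eqref{eq:eta} and $\bar g>\bar h$, the first expressions give $c_Q<c_P+\pi$ and the second give $c_P<c_Q+\pi$.
\end{proof}

\begin{prop}\label{pr:cauchy}
The map $\pr\circ m:X_\Lambda\to\R^2$ is a homeomorphism. Thus $m(X_\Lambda)$ is a Cauchy surface of $\Omega(\Lambda)$, and $X_\Lambda\cup\Lambda$ is a closed disk.
\end{prop}

\begin{proof}
The map is injective by Lemma \ref{lm:acausal}, hence open by Proposition \ref{pr:local} and invariance of domain. It is proper by Lemma \ref{lm:compact}. In view of (F2), it remains to show that $X_\Lambda\neq\emptyset$.

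Suppose first that $\Lambda$ is the graph of a homeomorphism $f$. For $k\in G$, the oscillation of $k\circ f-\id$ is less than $\pi$, and it tends to $\pi$ as $k$ diverges in $\mathrm{PSL}_2(\R)$. Choose $k$ minimizing it, and let $c_-<c_+$ be the extreme values of $k\circ f-\id$. The maps $a\mapsto k^{-1}(a+c_\pm)$ touch $\Lambda$ from above and from below, along disjoint sets. If these sets were not linked, composing $k$ with a small translation would decrease the oscillation. So $X_\Lambda\neq\emptyset$.

In general, approximate $\Lambda$ by graphs of homeomorphisms, and apply Lemma \ref{lm:compact} to the points lying over $0\in\R^2$.
\end{proof}

We orient $X_\Lambda$ as a disk bounded by $\Lambda$. This completes the proof of Theorem \ref{tm:main}(1).

\subsection{Leaves and their ends}

A vertical leaf is \emph{generic} if it avoids the cone points and $g$ has a unit derivative across it. Almost every vertical leaf is generic, and $A(g)$ has two points on such a leaf. Generic horizontal leaves are defined using $h$.

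\begin{lemma}\label{lm:ends}
Let $\ell$ be a generic vertical leaf.
\begin{enumerate}
\item The two ends of $\ell$ converge to the two points of $A(g)$. If $h$ is bounded along an end, the limit of this end is also a lower contact point.
\item When one crosses $\ell$ horizontally at unit speed, into the side bounded by the arc $I\subset\Lambda$,
\begin{equation}\label{eq:ode}
g^{-1}\dot g=E_{a(I)},\qquad \dot gg^{-1}=E_{b(I)}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $g=\id$ on $\ell$, with contact points $\xi_1=(0,0)$ and $\xi_2=(\pi/2,\pi/2)$. By \eqref{eq:R}, along $\ell$ we have
\[R=\begin{pmatrix}r_1&-B\\C&r_2\end{pmatrix},\qquad g-h=\begin{pmatrix}1-r_2&-B\\C&1-r_1\end{pmatrix},\qquad r_1,r_2\geq0,\quad B,C>0.\]
Moreover $r_1+r_2<2$ and $BC\leq1$. Consider a sequence in $\ell$ converging to $\xi\in\Lambda$. If $h$ is unbounded along it, then on a subsequence exactly one of $B,C$ diverges, so $\xi$ is $\xi_1$ or $\xi_2$. Otherwise a subsequence has $h\to h_\infty$, and $g-h_\infty$ is a multiple of $\hat\xi$. Then $L_\xi(g)=L_\xi(h_\infty)$, so both vanish, and $\xi\in A(g)\cap A(h_\infty)$. Since the limit set of an end is connected, each end converges to $\xi_1$ or to $\xi_2$.

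The contact points of $h$ separate $\xi_1$ from $\xi_2$. By Lemma \ref{lm:arc}(2) and \eqref{eq:two}, the functions $C=L_{\xi_1}(g-h)$ and $B=L_{\xi_2}(g-h)$ are strictly monotone along $\ell$, in opposite directions. The ratio $C/B$ tends to $0$ at an end converging to $\xi_1$, and to $\infty$ at an end converging to $\xi_2$. So the two limits differ, which proves (1). We also see that $L_\xi(g-h)$ decreases as one moves along a leaf towards its endpoint $\xi$.

Apply this to a generic horizontal leaf crossing $\ell$. It has an endpoint $\xi$ in the interior of $I$, and we get $L_\xi(\dot g)<0$. This fixes the sign in Lemma \ref{lm:arc}(2), and gives (2).
\end{proof}

\begin{lemma}\label{lm:envelope}
The monotone functions $\inf_{X_\Lambda}g$ and $\sup_{X_\Lambda}h$ both have $\Lambda$ as their graph, once their jumps are filled in.
\end{lemma}

\begin{proof}
Otherwise some open set of points $\zeta\in\R^2$ lies below every $g$ and above every $h$. As $g<h+\pi$, the form $L_\zeta$ is positive on $m(X_\Lambda)$. Passing to the boundary, $L_\xi(\hat\zeta)=L_\zeta(\hat\xi)\geq0$ for all $\xi\in\Lambda$. By (F1) this cannot hold on an open set.
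\end{proof}

\section{Proof of uniqueness}\label{sc:unique}

We now prove Theorem \ref{tm:main}(2). Identify $X_\Lambda$ and $X_{\Lambda'}$ with a single flat surface $X$. Primes refer to $\Lambda'$, and all leaves are taken generic for both meridians.

By Lemma \ref{lm:ends}, the cyclically ordered set of ends of leaves maps monotonically to $\Lambda$ and to $\Lambda'$. The image in $\Lambda\times\Lambda'$ extends to a monotone closed curve, by taking the closure and filling the gaps. We obtain continuous non-decreasing functions $a,b,a',b'$ of a parameter $s\in\R$, each increasing by $\pi$ over a period, such that $\Lambda(s)=(a,b)$ and $\Lambda'(s)=(a',b')$ run through the two meridians. Each lifted end $e$ has a parameter $s(e)$, which is non-decreasing in $e$. We write $a(e)$ for $a(s(e))$, and so on.

The main step is the following statement.

\begin{prop}\label{pr:left}
There is $M\in G$ such that $a'(e)=M(a(e))$ modulo $\pi$ for almost every end $e$.
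\end{prop}

If this fails, we will find finitely many parameters where $a=a'$, and compare a projective invariant of the values of $b$ and of $b'$ there. The vertical leaves give one inequality, the horizontal leaves give the opposite one, and one of the two is strict.

\subsection{Finite earthquakes}

Fix a regular point $z_0\in X$. Let $\lambda$ be a finite set of vertical leaves avoiding $z_0$, with weights $w_\ell>0$. A \emph{placement} is a non-decreasing map $p$ from the lifted ends of $\lambda$ to $\R$, increasing by $\pi$ over a period, and taking distinct values modulo $\pi$ at the two ends of each leaf. Placements form a convex set containing $a$ and $a'$.

Let $I_\ell=[p(v),p(u)]$, where $v$ and $u$ are the first and last ends of the side of $\ell$ not containing $z_0$. Let $\Phi^p(z)$ be the product of the $\exp(w_\ell E_{I_\ell})$ over the leaves separating $z_0$ from $z$, in the order in which they are met. Then $F^p=\min_z\Phi^p(z)$ is the boundary map of a finite earthquake. It is an increasing homeomorphism of $\R$. Between the positions of two consecutive ends it equals $\Phi^p(z)$, for $z$ in the adjacent component of $X\setminus\lambda$.

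\begin{lemma}\label{lm:approx}
There are such weighted sets $\lambda_k$, avoiding any given negligible set of leaves, for which $F_k=g(z_0)F^a$ and $F_k'=g'(z_0)F^{a'}$ have the following properties.
\begin{enumerate}
\item Their graphs converge to $\Lambda$ and to $\Lambda'$.
\item $F_k(a(e))-b(e)$ and $F'_k(a'(e))-b'(e)$ tend to $0$, uniformly over the ends $e$ of $\lambda_k$.
\end{enumerate}
We may also require that the weights tend to $0$, and that $\lambda_k$ converges weakly to $|dx|$ on a given horizontal segment.
\end{lemma}

\begin{proof}
Let $K\ni z_0$ be a connected finite union of compact horizontal and vertical segments avoiding the cone points. The vertical leaves meeting $K$ have finite transverse measure $W$. Draw $N$ of them independently according to this measure, and give each the weight $W/N$. By the Glivenko--Cantelli theorem, the resulting measures converge to $|dx|$ on each horizontal segment of $K$ as $N\to\infty$, almost surely.

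The product $\Phi^a(z)$ can be computed along any path in $K$, since a leaf crossed back and forth cancels out. Along a horizontal segment it is a Riemann product for the equation \eqref{eq:ode}. The coefficient of this equation has bounded variation, because the intervals are nested. So $g(z_0)\Phi^a\to g$ uniformly on $K$. This gives (2), since $g(a(e))=b(e)$ on the leaf of $e$.

Every component of $X\setminus\lambda$ meets $K$, so $g(z_0)F^a\to\min_Kg$. The same holds for $\Lambda'$. Let $K$ increase to a dense set, use Lemma \ref{lm:envelope}, and take a diagonal sequence.
\end{proof}

\subsection{A monotonicity property}

Let $n\geq2$ and let $\eps_1,\dots,\eps_{2n}$ be alternating signs. For $y_1<\dots<y_{2n}<y_{2n+1}=y_1+\pi$ set
\[\mu(y)=\sum_{i=1}^{2n}\eps_i\log\sin(y_{i+1}-y_i).\]
Each point appears once with each sign. So $\mu$ is $G$-invariant, and equals $\sum\eps_i\log|y_{i+1}-y_i|$ in any affine coordinate.

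Divide the ends of $\lambda$ into consecutive blocks $J_1,\dots,J_{2n}$, possibly empty, and fix $c_1<\dots<c_{2n}<c_{2n+1}=c_1+\pi$. Consider the placements with $p(J_i)\subset[c_i,c_{i+1}]$. Then $y_i=F^p(c_i)$ is given by a fixed product of translations, so $\mu(y)$ is a smooth function of $p$.

\begin{lemma}\label{lm:mono}
Let $v\in J_j$ and $u\in J_l$ be the two ends of a leaf, in either order. Then
\[\eps_j\,\frac{\partial\mu(y)}{\partial p(v)}\geq0.\]
More precisely, this derivative is the variation of $\mu$ when the $y_i$ on the positive arc from $v$ to $u$ flow along a positive parabolic vector field vanishing at $F^p(u)$. Such a variation is non-zero if $l\neq j$ and $F^p(u)\notin\{y_j,y_{j+1}\}$ modulo $\pi$.
\end{lemma}

\begin{proof}
Let $T$ be the translation attached to the leaf. In an affine coordinate with $p(u)=\infty$, it is a homothety centered at $p(v)$. Moving $p(v)$ forward composes $T$ with the flow of $(1-e^{-2w})\partial_x$ if $v$ is the first end, and of $(1-e^{2w})\partial_x$ if $v$ is the last end. This affects only the $y_i$ on the side away from $z_0$. In the second case, $G$-invariance allows us to apply the opposite field to the remaining $y_i$ instead. This proves the description of the derivative.

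If $l=j$, either all the $y_i$ move or none does, and the derivative vanishes. Otherwise, take the affine coordinate in which the field is $\partial_y$, so that $F^p(u)=\infty$. The points are ordered as $y_{l+1}<\dots<y_j<y_{j+1}<\dots<y_l$, where the first or the last may be infinite. The points $y_{j+1},\dots,y_l$ move at unit speed. So the derivative is
\[\frac{\eps_j}{y_{j+1}-y_j}+\frac{\eps_l}{y_l-y_{l+1}}.\]
The second denominator is at least the first, and is strictly larger when the first is finite.
\end{proof}

\subsection{Light-like segments}

The next lemma is only needed when a meridian contains light-like segments.

\begin{lemma}\label{lm:light}
Let $e$ be an end of a horizontal leaf such that $\Lambda(e)$ lies on a light-like segment of $\Lambda$. Then $a'(s)=a'(e)$ for all $s\geq s(e)$ with $\Lambda(s)=\Lambda(e)$. For an end of a vertical leaf, the same holds with $s\leq s(e)$.
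\end{lemma}

\begin{proof}
The second statement is the mirror image of the first. Follow the horizontal ray towards $e$ at unit speed. The vertical leaves it crosses cut off nested arcs $I(t)\subset\Lambda$ with $\Lambda(e)$ in their interior. Their endpoints are upper contact points, so these arcs contain the whole segment. By \eqref{eq:ode}, one of $g^{-1}\dot g$ and $\dot gg^{-1}$ is bounded. If the ray had finite length, $g$ would be bounded along it. Then $\Lambda(e)$ would be both an upper and a lower contact point, by Lemma \ref{lm:ends}(1). This is impossible on a light-like segment, so the ray has infinite length.

Suppose that $a'(e)<x<a'(s)$. The ends $v_t,u_t$ of the leaves crossed satisfy $a'(v_t)\leq a'(e)$ and $a'(s)\leq a'(u_t)$. The first bound of Lemma \ref{lm:nested}, applied to $\Lambda'$, gives $g'_t(x)-g'_t(a'(v_t))\to0$ as $t\to\infty$. But $g'_t(a'(v_t))=b'(v_t)\leq b'(e)$, and $g_t'$ lies above $\Lambda'$. So $\Lambda'$ is horizontal just to the right of $\Lambda'(e)$. This is impossible at a lower contact point.
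\end{proof}

\subsection{Proof of Proposition \ref{pr:left}}

Let $S$ be the set of parameters all of whose neighborhoods contain a non-negligible set of ends. Almost every end lies in $S$. Consider the linear forms $L_{(a(s),a'(s))}$ for $s\in S$.

\medskip
\noindent\textbf{1st step: the proposition holds if these forms do not span.}
They then all vanish on some $Y\neq0$. If $\det Y>0$ we are done. If $\det Y<0$, then $(a,a')$ takes only two values on $S$, by \eqref{eq:two}. These are the values at the two ends of a leaf. They differ in both coordinates, so they lie on the graph of an element of $G$.

If $Y$ has rank one, there are $a_0,a_0'$ such that almost every end has $a=a_0$ or $a'=a_0'$ modulo $\pi$. So almost every leaf has one end of each kind. Two crossing leaves give distinct points of $\Lambda'$ over $a_0'$, so $\Lambda'$ has a vertical segment there. The vertical ends over $a_0'$ all converge to its top. By Lemma \ref{lm:light}, with $\Lambda$ and $\Lambda'$ exchanged, $a$ takes a single value $a_1\neq a_0$ on them. Likewise it takes a single value $a_2$ on the horizontal ends over $a_0'$.

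By the mirror image of \eqref{eq:ode}, all the maps $h$ differ by translations with axis $\{a_0,a_2\}$. By Lemma \ref{lm:envelope}, $\Lambda$ is then a smooth graph away from $a_0$ and $a_2$. It is not a smooth graph at $a_1$, where it is touched from above by two transverse graphs. So $a_1=a_2$. The same argument applies to $\Lambda'$. Thus $(a,a')$ again takes only two values.

\medskip
From now on we assume that the forms span, and we derive a contradiction.

\medskip
\noindent\textbf{2nd step: marked points.}
Choose four points of $S$ with independent forms, and an invertible $Y$ on which these forms have alternating signs. By \eqref{eq:two}, $\det Y>0$. So $\sin(M(a)-a')$ alternates at these four points for some $M\in G$. Choose the lift $M$ so that $M(a)-a'$ vanishes somewhere. Then $|M(a)-a'|\leq\pi$ everywhere. After moving $\Lambda$ by an isometry, $a'-a$ therefore has alternating signs at four points of $S$.

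This function is continuous and has bounded variation, so almost all its level sets are finite modulo the period. After adding a small constant to $a$, we may assume that it has finitely many zeros per period, and that almost no end lies at a zero. Call an interval between consecutive zeros \emph{essential} if it meets $S$. Between any two consecutive essential intervals of opposite signs, choose a zero at which $a'-a$ changes sign in the corresponding direction. We get parameters $s_1<\dots<s_{2n}$ with $n\geq2$. Each $J_i=(s_i,s_{i+1})$ contains an essential interval, and $a'-a$ has the same sign $\eps_i$ at almost every end in $J_i$. These signs alternate.

Set $c_i=a(s_i)=a'(s_i)$, $b_i=b(s_i)$ and $b_i'=b'(s_i)$. If $a$ were constant between two consecutive zeros, then $a'$ would be equal to it there. So the $c_i$ are strictly increasing.

The $b_i$ are strictly increasing too. Otherwise $\Lambda$ is horizontal on an essential interval, which contains an end $e$. Suppose that $e$ is horizontal, the other case being the mirror image. Then $\Lambda(e)=\Lambda(s)$, where $s$ is the right endpoint of the interval. Lemma \ref{lm:light} gives $a'(e)=a'(s)=a(s)=a(e)$, which is absurd. The same holds for the $b_i'$. So $\mu(b)=\mu(b_1,\dots,b_{2n})$ and $\mu(b')$ are defined.

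\medskip
\noindent\textbf{3rd step: $\mu(b')\geq\mu(b)$.}
Take $\lambda_k$ from Lemma \ref{lm:approx}, with all its ends in essential intervals. Let $e^-$ and $e^+$ be the ends of $\lambda_k$ just before and just after $s_i$. We claim that there are $c_i^k\to c_i$ such that, for large $k$,
\begin{equation}\label{eq:ck}
c_i^k\in[a(e^-),a(e^+)]\cap[a'(e^-),a'(e^+)],\qquad F_k(c_i^k)\to b_i,\qquad F_k'(c_i^k)\to b_i'.
\end{equation}

Suppose that $a'-a$ goes from negative to positive at $s_i$; otherwise exchange $\Lambda$ and $\Lambda'$. Choose $x_k\to c_i$ with $F_k(x_k)\to b_i$, and let $c_i^k$ be the point of $[a(e^-),a(e^+)]$ closest to $x_k$. This interval contains $c_i$, so $c_i^k\to c_i$. If $c_i^k=a(e^-)>x_k$, then
\[F_k(x_k)\leq F_k(c_i^k)=b(e^-)+o(1)\leq b_i+o(1),\]
and similarly if $c_i^k<x_k$. So $F_k(c_i^k)\to b_i$.

If no zero of $a'-a$ separates $e^-$ from $s_i$, then $a'(e^-)<a(e^-)\leq c_i^k$. Otherwise $a'(e^-)$ is at most a fixed number less than $c_i$. In both cases $a'(e^-)\leq c_i^k$ for large $k$, and likewise $c_i^k\leq a'(e^+)$. Finally, $a'<c_i$ just before $s_i$ and $a'>c_i$ just after. So $\Lambda'$ has a single point over $c_i$, and $F_k'(c_i^k)\to b_i'$. This proves \eqref{eq:ck}.

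Now move the placement linearly from $a$ to $a'$, keeping the points $c_i^k$ fixed. The ends in $J_i$ move with the sign $\eps_i$. By Lemma \ref{lm:mono}, $\mu$ does not decrease. Letting $k\to\infty$ gives $\mu(b')\geq\mu(b)$.

\medskip
\noindent\textbf{4th step: the inequality is strict if a non-negligible set of vertical leaves joins two different intervals.}
Name the ends $v\in J_j$ and $u\in J_l$ so that $l\neq j,j-1$, which is possible as $2n\geq4$. Exchanging $\Lambda$ and $\Lambda'$ reverses the signs $\eps_i$ and preserves the inequality. So we may assume that $\eps_j=1$. For these leaves,
\begin{equation}\label{eq:u}
b_{j+1}<b(u)\leq b_{j-1}+\pi<b_j+\pi.
\end{equation}
Only the first inequality needs proof. If $b(u)=b_{j+1}$, then $\Lambda(u)=\Lambda(s_{j+1})$, because $\Lambda(u)$ is an upper contact point. But $a>a'\geq c_{j+1}$ just after $s_{j+1}$, so this is impossible.

The ends of the leaves crossing a horizontal segment vary monotonically. So there is a compact horizontal segment $\sigma$ all of whose generic leaves, including the first and the last, join $J_j$ to $J_l$. Then \eqref{eq:u} holds uniformly on $\sigma$. Orient $\sigma$ so that $v$ increases, take its initial point as $z_0$, and let $v_0$ be the corresponding end. We can choose $z_0$ so that $a(v)$ is continuous there and $a(v_0)<a'(v_0)$. After shortening $\sigma$, there is then a number $r$ with
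\[\sup\nolimits_\sigma a(v)<r<a'(v_0)\leq c_{j+1}.\]

We now go from $a$ to $a'$ in two stages. In the first, for $0\leq\tau\leq\tau_0<1$, we set
\[p_\tau(e)=(1-\tau)\,a(e)+\tau\max(a(e),r)\]
for the ends $e\in J_j$ that come after $v_0$, and leave the other ends fixed. These are placements lying between $a$ and $a'$. In the second stage we move linearly from $p_{\tau_0}$ to $a'$. By Lemma \ref{lm:mono}, every end contributes non-negatively to the variation of $\mu$ in both stages.

Consider, during the first stage, the products which give $F^{p_\tau}(c_i^k)$, and those which give $F^{p_\tau}(u)$ for leaves crossing $\sigma$. In them only first ends move. A moving end has position at most $r$, and the last end of its leaf has position at least $c_{j+1}>r$. The second bound of Lemma \ref{lm:nested} is a telescoping sum. It shows that all these points move at a speed bounded independently of $k$. So for a small fixed $\tau_0$ and large $k$, their images under $g(z_0)$ stay close to $b_i$ and to $b(u)$.

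By \eqref{eq:u}, we thus remain in a compact set of configurations on which the variation in Lemma \ref{lm:mono} is positive. For a leaf $\ell$ crossing $\sigma$, the end $v$ moves at a speed bounded below, and the product of the preceding translations stays in a compact subset of $G$. By \eqref{eq:T}, this leaf contributes at least $\delta w_\ell$ to $d\mu/d\tau$, with $\delta>0$ independent of $k$. Summing over these leaves and letting $k\to\infty$, we get $\mu(b')-\mu(b)\geq\delta\tau_0\,\mathrm{length}(\sigma)>0$.

\medskip
\noindent\textbf{5th step: conclusion.}
The mirror symmetry exchanges vertical and horizontal leaves and reverses the signs $\eps_i$. So $\mu(b')\leq\mu(b)$ as well, and neither inequality is strict. By the 4th step and its mirror image, almost every leaf has both ends in a single $J_i$. Two crossing leaves have alternating ends, so they have the same index $i$. This index is therefore almost everywhere constant on each flat square, and hence on $X$. But every $J_i$ contains a non-negligible set of ends. This contradiction proves Proposition \ref{pr:left}. \qed

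\begin{proof}[Proof of Theorem \ref{tm:main}(2)]
After an isometry, $a=a'$ modulo $\pi$ at almost every end. By \eqref{eq:ode} and its mirror image, $g'=k_+g$ and $h'=k_-h$ on $X$, for constants $k_\pm\in G$. Let $f$ be a monotone function with graph $\Lambda$. By Lemma \ref{lm:envelope}, both $k_+f$ and $k_-f$ have graph $\Lambda'$. If $f$ takes at least three values modulo $\pi$ at its points of continuity, then $k_+=k_-$, and this is the required isometry. Otherwise $\Lambda$ and $\Lambda'$ are rhombi, a case treated directly in Section \ref{ssc:rhombus}. Finally, an isometry acting trivially on $X_\Lambda$ fixes $\Lambda$ pointwise, so it is the identity.
\end{proof}

\section{Proof of existence}\label{sc:exist}

\subsection{Approximation by closed surfaces}

Let $q\neq0$ be a holomorphic quadratic differential on $D$, where $D$ is the unit disk or $\C$. Let $D_k=D$ in the first case, and let $D_k$ be the disk of radius $k$ in the second.

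\begin{lemma}\label{lm:closed}
There are holomorphic quadratic differentials $q_k$ on $D_k$, converging locally uniformly to $q$, and non-planar meridians $\Lambda_k$ with isomorphisms $U_k:X_{\Lambda_k}\to(D_k,q_k)$.
\end{lemma}

\begin{proof}
First approximate $q$ by a polynomial differential. Its Poincar\'e series over a closed surface group acting on $D_k$ converges absolutely and locally uniformly. Take a decreasing sequence of finite index subgroups with trivial intersection. The Poincar\'e series over these subgroups tend to the polynomial. So we can choose $q_k$ to be lifted from a closed surface.

The vertical and horizontal measured laminations of $q_k$ fill this surface. By \cite[Theorem 1.4]{BS}, any two measured laminations filling a closed surface of genus at least $2$ are the bending laminations of a maximal globally hyperbolic $AdS$ spacetime. Let $\Lambda_k$ be its limit curve. By Proposition \ref{pr:cauchy}, the quotient of $X_{\Lambda_k}$ is a closed flat surface. By Lemma \ref{lm:ends} its leaves have the same endpoints as the bending lines, and its transverse measures are the bending measures. A marked closed flat surface is determined by its vertical and horizontal measured laminations \cite{GM}. This gives $U_k$.
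\end{proof}

\subsection{An a priori estimate}

\begin{lemma}\label{lm:apriori}
Suppose that $z=(g,h)$ is the center of a flat square $(-r,r)^2$ in $X_\Lambda$, and normalize so that $h=\id$ and $g=\id+\theta$. Let $\delta=\frac\pi{16}\min(1,r/2)$. Then $\theta\geq\delta$. Moreover, at some point of the square, one of the two support maps differs by at least $\delta$, in the uniform norm, from its value at $z$.
\end{lemma}

\begin{proof}
Choose four generic leaves, one in each direction from $z$, at distances between $r/2$ and $r$. Consecutive ones cross, so the four arcs that they cut off from $z$ cover $\Lambda$. One of these arcs projects to an interval $I$ of abscissae of length at least $\pi/4$. Suppose that its leaf is vertical; the other case is the mirror image.

Move horizontally from $z$ to this leaf. Then $g$ becomes $g\Phi$, where by \eqref{eq:ode} the map $\Phi$ is obtained by flowing along fields $E_{[v,u]}$ with $[v,u]\supset I$, innermost first. Such a field moves $a\in[v,u]$ backward at speed $2/(\cot(a-v)+\cot(u-a))$. This exceeds $\pi/16$ when $a$ is at distance at least $\pi/16$ from $v$ and $u$. So $\Phi$ moves the midpoint of $I$ backward by at least $\delta$. On the other hand $g\Phi\geq h$, that is, $\Phi\geq\id-\theta$.
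\end{proof}

\subsection{Convergence of bending surfaces}

We identify every bending surface with $\R^2$ by Proposition \ref{pr:cauchy}. Suppose that $\Lambda_k\to\Lambda$, with $\Lambda$ non-planar. By Lemma \ref{lm:compact}, the maps $(g_k,h_k):\R^2\to G\times G$ converge locally uniformly to $(g,h)$. Near a regular point of $X_\Lambda$, the surface $X_{\Lambda_k}$ is a product of two arcs as in Lemma \ref{lm:arc}. By part (3) of that lemma, natural coordinates of $X_{\Lambda_k}$ converge there to a natural coordinate of $X_\Lambda$.

\begin{lemma}\label{lm:kernel}
Let $p\in D$ with $q(p)\neq0$. After passing to a subsequence and applying isometries, the meridians $\Lambda_k$ of Lemma \ref{lm:closed} converge to a non-planar meridian $\Lambda$. Moreover the $U_k$ converge locally uniformly to an isomorphism $U$ from $X_\Lambda$ onto an open subset of $(D,q)$ containing $p$.
\end{lemma}

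\begin{proof}
For large $k$, the point $p$ is the center of a flat square of fixed size for $q_k$, contained in a fixed compact set where $q\neq0$. Normalize $\Lambda_k$ at $z_k=U_k^{-1}(p)$ as in Lemma \ref{lm:apriori}. Along a subsequence, $\theta_k\to\theta\in[\delta,\pi/2]$ and $\Lambda_k\to\Lambda$. The limit lies between the graphs of $\id$ and $\id+\theta$, and touches them alternately at four points. So it is non-planar, and $z_k$ converges to a point $z\in X_\Lambda$.

By the last assertion of Lemma \ref{lm:apriori}, the squares around $z_k$ do not shrink to $z$ in $\R^2$. So they meet a fixed small circle around $z$ which contains no cone point of $X_\Lambda$. Along a subsequence, we find points $w_k$ converging to a regular point $w$ of $X_\Lambda$, such that $U_k(w_k)$ converges to a regular point of $q$. In natural coordinates $U_k$ has the form $\zeta\mapsto\pm\zeta+c$. So a subsequence converges near $w$ to a non-constant conformal map.

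The $U_k$ are injective, so outside a small neighborhood of $w$ they omit a fixed disk. Apply the theorems of Montel and Hurwitz in the converging natural coordinates. A subsequence converges, away from the cone points, to an injective holomorphic map $U$ with values in $D$. The image under $U_k$ of a small disk around a cone point is enclosed by the image of its boundary. So $U$ extends across the cone points, and the convergence is uniform there too. Finally, $U^*q$ is the differential of $X_\Lambda$, since natural coordinates converge on both sides, and $U(z)=p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:main}(3)]
By uniformization, a simply connected flat surface is some $(D,q)$. Apply Lemma \ref{lm:kernel} and let $W=U(X_\Lambda)$. Suppose that $W\neq D$. Since $W$ is simply connected, it is not the complement of a non-empty discrete set. So its boundary in $D$ contains a point $p^*$ with $q(p^*)\neq0$.

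Apply Lemma \ref{lm:kernel} again at $p^*$, to the subsequence already chosen. We get isometries $\gamma_k$ with $\gamma_k\Lambda_k\to\Lambda^*$, and an open image $W^*\ni p^*$. Pick $p'\in W\cap W^*$. Then $U_k^{-1}(p')$ converges to a point of $X_\Lambda$, and $\gamma_kU_k^{-1}(p')$ converges to a point of $X_{\Lambda^*}$. The isometry group acts properly on the pairs $(g,h)$ with $h^{-1}g$ elliptic. So $(\gamma_k)$ is bounded.

Since $\gamma_kU_k^{-1}(p^*)$ converges, the points $U_k^{-1}(p^*)$ are bounded in $\R^2$. Any of their limit points is mapped by $U$ to $p^*$. So $p^*\in W$, a contradiction.
\end{proof}

\section{Spacetimes and earthquakes}

\begin{proof}[Proof of Theorem \ref{tm:spacetimes}]
By \cite[Section 11]{barbot} and \cite{BB}, the non-Fuchsian spacetimes considered are exactly the quotients $\Omega(\Lambda)/\Gamma$, where $\Lambda$ is non-planar and $\Gamma$ is a group of isometries preserving $\Lambda$ and acting freely and properly discontinuously on $\Omega(\Lambda)$. The map $m$ is equivariant, so $X_\Lambda/\Gamma$ is a flat surface embedded as a Cauchy surface.

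Conversely, by Theorem \ref{tm:main}, the universal cover of a flat surface is some $X_\Lambda$, and its deck group $\Gamma$ acts by isometries preserving $\Lambda$. The points of the Cauchy surface $m(X_\Lambda)$ that are causally related to a given compact subset of $\Omega(\Lambda)$ form a compact set. So $\Gamma$ acts properly discontinuously on $\Omega(\Lambda)$. It acts freely because it is torsion-free. Finally, an isomorphism of flat surfaces lifts to the universal covers. By Theorem \ref{tm:main}(2), it comes from an isometry conjugating the two groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:laminations}]
Let $u,u'$ be two solutions, with images $\Lambda,\Lambda'$, and let $\phi=u'\circ u^{-1}$. The trees $\Sigma_\pm$ are dual to the bending laminations. So $\phi$ induces length-preserving bijections $g\mapsto g'$ from $\Sigma_\pm$ to $\Sigma'_\pm$, with $A(g')=\phi(A(g))$. These define an isomorphism $X_\Lambda\to X_{\Lambda'}$, which is induced by an isometry $\gamma$. The orientation-preserving homeomorphism $\psi=\gamma^{-1}\phi$ of $\Lambda$ then preserves the pair of endpoints of each generic leaf.

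These endpoints are dense. Indeed, over an arc containing none of them, the maps $F_k$ of Lemma \ref{lm:approx} agree with elements of $G$ lying above $F_k$. In the limit, $\Lambda$ agrees there with an element of $G$ lying above $\Lambda$. By mirror symmetry the same element lies below $\Lambda$, so $\Lambda$ would be planar.

In particular $\psi$ preserves two distinct pairs of points which do not cross, so it has a fixed point. It then has no orbit of order two, and it fixes all endpoints. So $\psi=\id$ and $u'=\gamma\circ u$.

For the last statement, consider a fixed point $[u_1]$ of the composition of two left earthquakes, and let $u_2$ be the image of $u_1$ under the first of them. Then $u_2$ is also the image of $u_1$ under the right earthquake along the other lamination. By Mess's correspondence \cite[Proposition 22]{mess} and the uniqueness of earthquakes \cite{thurston}, the parameterized meridian $(u_1,u_2)$ is bent along the halves of the two laminations. So $[u_1]$ is unique.
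\end{proof}

\section{Examples}\label{sc:examples}

\subsection{The rhombus}\label{ssc:rhombus}

Up to isometry, a rhombus is the staircase through $(0,0)$, $(0,\frac\pi2)$, $(\frac\pi2,\frac\pi2)$, $(\frac\pi2,\pi)$. Let $d_t=\mathrm{diag}(e^t,e^{-t})$, and let $j$ be the rotation by $\pi/2$. Then $\Sigma_+=\{jd_x\}$ and $\Sigma_-=\{d_y\}$. All pairs have disjoint and linked contact sets, so $X_\Lambda=(\C,dz^2)$.

The isometry $Y\mapsto d_tYd_s^{-1}$ acts by $(x,y)\mapsto(x-t-s,\,y+t-s)$, and conjugation by $j$ acts by $z\mapsto-z$. So every automorphism of this flat surface is induced by an isometry, as needed in Section \ref{sc:unique}.

\subsection{A strip}

In affine coordinates, let $f(x)=\min(x,e^{-2w}x)$ with $w>0$. Then $\Sigma_+$ is the segment of maps $x\mapsto e^{-2t}x$, $0\leq t\leq w$, and $\Sigma_-$ is an orbit of the dilations. The bending surface is the strip $(0,w)\times\R$.

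Up to mirror symmetry this is the example of \cite[Section 6.2]{MS}, where it is observed that the pair of laminations is no longer realizable once an atom is added to the diffuse one. The modified pair defines the same strip, and only changes the way a circle is attached to it. Theorem \ref{tm:main} shows that there is no freedom in attaching this circle.

\subsection{A half-plane}

Let $\Lambda$ be the graph of $x\mapsto e^x$, completed by a vertical segment over $x=\infty$. Its support maps are
\[g_s(x)=\frac{e^s}{1-(x-s)},\qquad h_t(x)=e^t(1+x-t).\]
The first touches $\Lambda$ at $x=s$ and $x=-\infty$, the second at $x=t$ and $x=+\infty$. The arclength parameters are $s/2$ and $t/2$, and the contact sets are disjoint and linked exactly when $t<s$. So the bending surface is a Euclidean half-plane bounded by a diagonal line.

\end{document}
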